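\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\wn}[1]{|#1|_{\mathcal A}}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\bu}{\mathbf u}
\newcommand{\be}{\mathbf e}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\LL}{\langle\Lambda\rangle}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Hypersonic flow onto a blunt body without symmetry]
{Hypersonic Euler flow onto a three-dimensional blunt body without symmetry and the entropy on its surface}
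\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hypersonic flow; full Euler system; detached shock; stagnation streamline; maximal entropy}
\subjclass[2020]{35Q31, 35M30, 35R35, 76H05, 76K05, 76L05}

\begin{abstract}
Behind the bow shock of a blunt body the flow is rotational and changes type. We construct such flows for the full steady Euler system in three dimensions, with no symmetry assumption. The nose of the body is any analytic surface close to a sphere, the Mach number is large, and the adiabatic index is close to one. The solution contains the shock, the stagnation point and the transition to supersonic flow. We then answer the classical question whether the body is wetted by the streamline of maximal entropy. In general it is not. To leading order, the stagnation streamline meets the shock at a slope proportional to the gradient of the mean curvature at the nose. When this slope is not zero, the vorticity is unbounded at the body. The proof perturbs a limit solution whose shock lies on the wall. Its estimates are made on a sphere in $\mathbb C^2$ that encloses the subsonic region, where the change of type is not seen.
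\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A body with a rounded nose that moves faster than sound is preceded by a detached shock. The gas is subsonic behind the front part of the shock, comes to rest at a point of the body, and accelerates to supersonic speed along the flanks. Since the shock is curved, each streamline receives its own entropy, and the flow is rotational. To determine this configuration for a given body is the blunt body problem \cite{CF,HP}. It combines a free boundary, a change of type and a stagnation point. In three dimensions without symmetry there is one more difficulty: vortex lines can be stretched without bound as they wrap around the nose. In this paper we solve the problem for hypersonic flow past nearly spherical noses, and we use the solution to decide which streamline wets the body.

Write points of space as $(x,Y)\in\mathbb R\times\mathbb R^2$ and the velocity as $\bu=(u,U)$. The steady Euler system for a polytropic gas with $\gamma>1$ is
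\begin{equation}\label{euler}
\dv(\rho\bu)=0,\qquad \dv(\rho\bu\otimes\bu)+\nabla p=0,\qquad \dv(\rho\bu\mathcal H)=0,
\end{equation}
where $\mathcal H=\frac12|\bu|^2+\frac{\gamma p}{(\gamma-1)\rho}$. The entropy is $\Sigma=\log(p\rho^{-\gamma})$. The incoming flow has $\rho=1$, $\bu=(1,0)$ and pressure $p_\infty=1/(\gamma\mathbf M^2)$, where $\mathbf M$ is its Mach number. Our small parameter is
\[
\eps:=\frac1{\gamma\mathbf M^2}+\frac{\gamma-1}{2\gamma}.
\]
The density behind a normal shock is $(\gamma+1)/(2\gamma\eps)$. No relation between the two terms in $\eps$ is assumed.

Near its nose the body is $\{x>b(Y)\}$, and the origin is placed so that $b(0)=0$ and $\nabla b(0)=0$. The unit sphere corresponds to $b_0(Y)=1-\sqrt{1-Y_1^2-Y_2^2}$. We consider the following bodies.
\begin{description}
\item[Nearly spherical nose] The function $b$ extends holomorphically to the ball $\{y\in\mathbb C^2:|y|^2<1/2\}$, and $\eta:=\sup|b-b_0|$, taken over this ball, is small.
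\end{description}

{\bf Problem 1 (Free boundary value problem).} Find a shock $\mathsf S:x=\sigma(Y)$ and a solution of \eqref{euler} in
\[
\Omega=\{\sigma(Y)<x<b(Y),\ |Y|^2<3/8\}
\]
which satisfies the slip condition $u=U\cdot\nabla b$ on the wall $\mathsf W:x=b(Y)$. On $\mathsf S$ it must satisfy the entropy condition $\rho>1$ and the Rankine--Hugoniot conditions
\begin{equation}\label{RH}
\rho(u-U\cdot\nabla\sigma)=1,\quad p+u=1+p_\infty,\quad U+u\nabla\sigma=\nabla\sigma,\quad \mathcal H=\mathcal H_\infty .
\end{equation}
Nothing is prescribed on the lateral boundary of $\Omega$, through which the gas should leave at supersonic speed.

Our main results are the following.

\begin{thm}\label{thm1}
There are $\eta_0,\eps_0>0$ such that Problem 1 has a solution whenever $\eta\le\eta_0$ and $\eps\le\eps_0$. It has these properties.
\begin{enumerate}
\item The shock is analytic and strictly convex, and $C^{-1}\eps\le b-\sigma\le C\eps$. The flow is continuous on $\overline\Omega$ and smooth on $\overline\Omega\setminus\mathsf W$.
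\item The shock is normal to the incoming flow at exactly one point $Y=t_0$, and the flow behind this point is subsonic. For $|Y|^2\ge1/3$ the flow is supersonic and $U\cdot Y>0$.
\item There is exactly one stagnation point, and it lies on $\mathsf W$. Exactly one streamline from the shock tends to it. If this streamline crosses the shock at $Y=t_*$, then the entropy on $\mathsf W$ is constant and equals its value behind the shock at $t_*$.
\end{enumerate}
\end{thm}

The entropy of the flow is largest on the streamline through $t_0$. For an axisymmetric flow $t_*=t_0=0$. The second theorem shows that this coincidence is due to the symmetry.

\begin{thm}\label{thm2}
Fix $b$ with $0<\eta\le\eta_0$. As $\eps\to0$, the solution of Theorem \ref{thm1} satisfies
\begin{equation}\label{slope}
\nabla\sigma(t_*)=\eps^{3/2}\Big(\frac{\sqrt6}{60}\,\nabla\Delta b(0)+O(\eta^2)+o(1)\Big),
\end{equation}
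with an absolute constant in $O(\eta^2)$. Consequently there is an absolute constant $C_0$ with the following property. If $|\nabla\Delta b(0)|>C_0\eta^2$ and $\eps$ is small enough, then $t_*\ne t_0$, the entropy on the body is strictly less than the maximal entropy of the flow, and the vorticity is unbounded in every neighbourhood of the stagnation point.
\end{thm}

The vector $\nabla\Delta b(0)$ is twice the gradient of the mean curvature at the nose. The condition of Theorem \ref{thm2} holds for $b=b_0+\lambda Y_1^3$ with small $\lambda\neq0$. It also holds for a spheroid of small nonzero eccentricity at a fixed angle of attack in $(0,\pi/2)$.

\begin{rem}
The solution is constructed around the nose, up to and beyond the transition to supersonic flow. We do not treat its continuation further downstream, non-analytic bodies, or values of $\gamma$ away from $1$. We do not prove uniqueness among all entropy solutions, and Theorem \ref{thm2} concerns the solution that we construct.
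\end{rem}

Attached shocks on sharp wedges and cones have a large literature, for which we refer to \cite{HQ}. Much less has been published on detached shocks. Bae and Xiang \cite{BX} constructed planar potential flows past symmetric blunt wedges, subsonic behind the shock, and in \cite{BX2} they posed the extension to the full Euler system as an open problem. Elling \cite{E} recently obtained planar potential flows whose bow shock is of weak type at infinity. These are also subsonic behind the shock, and the body is an outcome of the construction. Hu \cite{Hu} found approximate transonic solutions for convex wedges. For the Euler system, the formal expansion in $\eps$ is due to Chester \cite{Ch} and Freeman \cite{Fr}, and measure solutions for $\eps=0$ are studied in \cite{JQY}. Three-dimensional transonic flows in ducts are constructed in \cite{WX}, and axisymmetric subsonic rotational flows past an obstacle in \cite{WWW}. We know of no earlier existence theorem for a detached shock in a three-dimensional rotational flow without symmetry.

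Whether $t_*=t_0$ has been debated since the first computations of asymmetric flows; see \cite{HP}. Mangler \cite{Ma} took the view that the two points agree, while the series solutions of Swigart \cite{Sw} suggested that they do not. Hayes \cite{Ha} showed on a constant density model that vorticity makes a three-dimensional stagnation point flow singular at the wall. More recently Sizykh \cite{Si} argued that $t_*=t_0$ in three dimensions, for flows assumed to be smooth up to the stagnation point. Theorem \ref{thm2} gives exact solutions for which both the conclusion and that smoothness assumption fail.

Our starting point is the idea of Hu and Qu \cite{HQ}, which builds on Hu and Zhang \cite{HZ}. A flow with large variation is treated as a perturbation of a limit solution whose shock lies on the wall. Conservation of mass makes the layer narrow, and narrowness turns bounds on derivatives into smallness. We use this in two steps. First, we choose coordinates in which the mass flux is prescribed, so that the free boundary is fixed and the thickness of the layer is an explicit integral of order $\eps$. Second, the narrow estimate (Theorem \ref{narrow}) makes the terms of lower order small.

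The third step of \cite{HQ}, an estimate along reflected characteristics, is not available in a subsonic region. We replace it as follows. The unknowns are taken to be holomorphic in the two tangential variables, on a ball of $\mathbb C^2$ that contains the subsonic region. The energy estimate is then made on the boundary of this ball. There the acoustic part of the system has a symbol with positive real part (Lemma \ref{sign}), and the transport operator is damping. No derivative normal to the wall is needed for the vortical part, and this allows the singularity in Theorem \ref{thm2}. Complex continuation was used for the inverse blunt body problem by Garabedian and Lieberstein \cite{GL}. That a degenerate operator can become elliptic after complexification is known from \cite{KKS} and, for Keldysh operators, from \cite{GZ}. We use no result of these papers.

The paper is organized as follows. Section \ref{s2} introduces the function spaces and rewrites Problem 1 on a fixed domain. Section \ref{s3} describes the limit solution and the linearized equations. Section \ref{s4} proves the a priori estimates and the existence of the solution. Section \ref{s5} studies the stagnation streamline and completes the proofs of both theorems.

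\section{Basic differential relations}\label{s2}

\subsection{Preliminary}
From now on $y\in\mathbb C^2$, the dot product is bilinear, and $\nabla$ and $\dv$ act in $y$. Put
\[
z=y\cdot y,\qquad \Lambda=y\cdot\nabla,\qquad \LL=\Lambda+1,\qquad \eta'=\eta+\sqrt\eps .
\]
Fix $R=\sqrt{2/5}$ and $R_1\in(R,1/\sqrt2)$. Constants $C$ are independent of $b$, $\gamma$ and $\mathbf M$.

Let $F=\sum F_n$ be the expansion of a holomorphic function on $\{|y|<R\}$ in homogeneous polynomials. With the normalized surface measure, set
\[
\wn F=\sum_n\sup_{|y|\le R}|F_n|,\qquad \nm F_k^2=\sum_n(1+n)^{2k}\int_{|y|=R}|F_n|^2 .
\]
If $F$ also depends on $\xi\in[0,1]$ and each $F_n$ is continuous in $\xi$, set
\[
\sn F=\sum_n\sup_{\xi}\sup_{|y|\le R}|F_n|,\qquad \sn F_{-1}=\sn{\LL^{-1}F}.
\]
Since $\sup|F_n|\le\sqrt{n+1}\,\nm{F_n}_0$, we have
\begin{equation}\label{emb}
\wn F\le C\nm F_2,\qquad \sn F\le C\sup_\xi\nm F_2,\qquad \nm F_2\le\wn F^{1/3}\nm F_3^{2/3}.
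\end{equation}
Let $\fA$ denote the space with norm $\sn\cdot$, or any of the spaces with norm $\wn\cdot+\lambda\nm\cdot_3$, $0\le\lambda\le1$. Let $\fA^{-1}=\LL\fA$. Finally put
\[
S=(\Lambda+2)^{-1}\nabla .
\]

\begin{lem}\label{alg}
Multiplication is bounded from $\fA\times\fA$ to $\fA$ and from $\fA\times\fA^{-1}$ to $\fA^{-1}$. The operator $\nabla$ is bounded from $\fA$ to $\fA^{-1}$, and $S$ is bounded on both spaces. The bounds are uniform in $\lambda$.
\end{lem}
\begin{proof}
On polynomials of degree $n$, the operator $\nabla$ costs a factor $Cn$ in the supremum norm and in $\nm\cdot_0$. For the norms $\wn\cdot$ and $\sn\cdot$, the product estimates hold because degrees add. In the Hilbert norms, estimate the factor of lower degree in each product $F_iG_{n-i}$ by its supremum. Young's inequality gives
\[
\nm{FG}_3+\nm{F\LL G}_2\le C\big(\wn F\nm G_3+\nm F_3\wn G\big).\qedhere
\]
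\end{proof}

We call a function \emph{known} if it is holomorphic on a fixed ball of radius larger than $R$, continuous in $\xi$, and bounded independently of the parameters. For explicit functions, $O(\delta)$ means $\delta$ times a known function. An operator has \emph{order zero} if it is a finite sum of compositions of the $S_i$ and of multiplications by known functions. Such operators are bounded in all the norms above.

A computation on monomials shows that $R^2S_i$ is the adjoint, for $\nm\cdot_0$, of multiplication by $y_i$. Moreover
\begin{equation}\label{Sid}
\begin{gathered}
S\cdot(yF)=F,\qquad y\cdot S=1-\LL^{-1},\\
S(FG)-FSG=(\Lambda+2)^{-1}\big(G\nabla F-(\Lambda F)SG\big).
\end{gathered}
\end{equation}
So the commutator of $S$ with a known function gains one derivative.

\subsection{The equations in mass flux coordinates}
The variable $\xi\in[0,1]$ runs from the wall to the shock. The gas near the wall has speed of order $\sqrt\eps$, and elsewhere it has speed of order $\xi$. We therefore use the weights
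\[
\varpi=\sqrt{\eps+(1-\eps)\xi^2},\qquad \theta=\frac{\sqrt\eps}\varpi,\qquad \dd m=\xi\varpi\dd\xi,\qquad \partial=\frac{\partial_\xi}{\xi\varpi},\qquad j=\theta^2\xi^2\varpi .
\]
They satisfy
\begin{equation}\label{weights}
\xi\le\varpi\le1,\quad \sqrt\eps\le\theta\le1,\quad j\le\eps,\quad \xi\theta_\xi=-(1-\theta^2)\theta,\quad \int_0^1\theta^2\dd m\le\eps .
\end{equation}
Define
\[
p_w=1-\tfrac43z,\qquad \ell=-\frac{2\log p_w}{z},\qquad N=\sqrt{1-\theta^2+\theta^2\ell},\qquad a=\frac1{p_wN}.
\]
The power series of the logarithm gives
\begin{equation}\label{series}
(1-z)\ell=\frac83\Big(1-\frac z3+\sum_{n\ge2}\Big(\frac43\Big)^{n-1}\frac{n-3}{3n(n+1)}z^n\Big),\qquad \frac{|n-3|}{3n(n+1)}\le\frac1{18}.
\end{equation}
Hence $\re\ell>0$ for $|z|\le1/2$, and $N$, $1/N$ and $a$ are known functions. We parametrize the layer by
\[
\Gamma(y,\xi)=\big(X(y,\xi),Y(y,\xi)\big),\qquad Y=ry,\qquad r=1-\int_\xi^1\theta^2a\dd m=1+O(\eps).
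\]
Put $\hat r=r+\Lambda r$ and $J=r\hat r=\det\nabla Y$. The factor $r$ turns the lines $y=\mathrm{const}$ towards the normal of the wall. It produces two cancellations in Lemma \ref{form}.

The unknowns are the scalars $X,\Pi$ and a vector $Q\in\mathbb C^2$. They determine vectors $V,\bar U$ and scalars $W,\bar u,T,p,A$ through
\begin{equation}\label{A}
\begin{gathered}
\bar u=V\cdot\nabla X+jWA,\qquad \bar U=(V\cdot\nabla)Y-jWay,\qquad Q=\bar u\nabla X+\sum_k\bar U_k\nabla Y_k,\\
S\cdot(V/W)=1,\qquad T=1-\nu\varpi^2(\bar u^2+\bar U\cdot\bar U),\\
\Pi=Jp+\xi^2\varpi\bar u,\qquad A=\frac{T}{JpW}-\frac{a\Lambda X}{\hat r},
\end{gathered}
\end{equation}
where $\nu=(\gamma-1)/(2\gamma\eps)\in(0,1)$. Put $B=V/W$ and $D_B=B\cdot\nabla-\xi\partial_\xi$. The differential equations are
\begin{equation}\label{E}
\left\{
\begin{aligned}
&\partial X=-\theta^2A,\\
&\partial\Pi=B\cdot\nabla\bar u+2\bar u+\theta^2\dv(arp\,y),\\
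&(D_B-1+\theta^2)Q=\bar u\big((B\cdot\nabla)\nabla X+j\nabla A\big)+\sum_k\bar U_kD_B\nabla Y_k-\frac{\theta^2T\nabla p}{pW}.
\end{aligned}\right.
\end{equation}

\subsection{Relations on the wall and on the shock}
The boundary conditions are
\begin{equation}\label{BC}
X=b(Y)\ \text{ at }\xi=0,\qquad \Pi=1+p_\infty\ \text{ and }\ Q=\nabla X\ \text{ at }\xi=1 .
\end{equation}

\begin{lem}\label{equiv}
Consider a solution of \eqref{A}--\eqref{BC} which is real for real $y$, smooth for $\xi>0$, and continuous with its $y$-derivatives up to $\xi=0$. Suppose that $W,p,T>0$ and that $\Gamma$ is injective. Then
\[
\bu=\varpi(\bar u,\bar U),\qquad p,\qquad \rho=\frac p{\eps T}
\]
satisfy \eqref{euler}, the slip condition, and \eqref{RH} with $\sigma=X(\cdot,1)$.
\end{lem}
\begin{proof}
The first two relations in \eqref{A} and the first equation in \eqref{E} say that $\bu=\varpi WD_B\Gamma$. So the material derivative is $\varpi WD_B$, and $\bu$ is tangent to the wall at $\xi=0$. For any function $F$,
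\begin{equation}\label{det}
\det\frac{\partial(F,Y)}{\partial(\xi,y)}=JF_\xi-rr_\xi\Lambda F=(JF)_\xi-\dv(rr_\xi Fy).
\end{equation}
For $F=X$ this equals $-\xi/(\rho\varpi W)$. Hence the mass flux in the variables $(y,\xi)$ is $(\xi B,-\xi^2)$. It is divergence free, because $S\cdot B=1$ means $\dv B=2$. The formula for $T$ is equivalent to $\mathcal H=\mathcal H_\infty$, which gives conservation of energy.

By \eqref{det} with $F=p$, the $x$ component of the momentum equation is
\[
\xi D_Bu=(Jp)_\xi-\dv(rr_\xi p\,y).
\]
This is the second equation in \eqref{E}. The components along $\partial_{y_i}\Gamma$ are $\varpi W\,\partial_{y_i}\Gamma\cdot D_B\bu=-\partial_{y_i}p/\rho$. Since $\varpi Q_i=\bu\cdot\partial_{y_i}\Gamma$, they give the third equation. These three directions are independent, as $J\ne0$.

At $\xi=1$ we have $Y=y$ and $\varpi=J=1$. The mass flux through this surface is $1$, and \eqref{BC} gives the second and third conditions in \eqref{RH}.
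\end{proof}

\section{A limit case}\label{s3}

\subsection{The limit solution for the sphere}
Let $f=(1-z)^{-1/2}$, so that $\nabla b_0=fy$. The \emph{spherical profile} is
\begin{equation}\label{sphere}
\begin{gathered}
X^s=b_0,\qquad \Pi^s=1-\tfrac43(1-\xi^3)z,\qquad Q^s=Nfy,\\
W^s=N/f,\quad B^s=y,\quad \bar u^s=Nz,\quad p^s=1-\tfrac13(4-\xi^3)z,\quad T^s=1-\nu\xi^2z .
\end{gathered}
\end{equation}
Its shock coincides with the wall, and $p^s$ is the Newton--Busemann pressure. This is the leading term of the formal theory in \cite{Ch,Fr}.

\begin{lem}\label{ift}
For small $\eps$, the relations \eqref{A} define $V,W,\bar u,\bar U,T,p,A$ as bounded holomorphic maps of $(\nabla X,\Pi,Q)$, on a ball of fixed radius in $\fA$ centred at the spherical profile. Up to $\eps$ times bounded holomorphic maps, they are given by
\begin{equation}\label{Ared}
\begin{gathered}
V=\bar U=g^{-1}Q,\quad g=I+\nabla X\otimes\nabla X,\qquad S\cdot(V/W)=1,\qquad \bar u=V\cdot\nabla X,\\
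T=1-\nu\varpi^2V\cdot Q,\qquad p=\Pi-\xi^2\varpi\bar u,\qquad A=\frac T{pW}-a\Lambda X .
\end{gathered}
\end{equation}
The same holds with $R$ replaced by any radius in $[R/2,R_1]$.
\end{lem}
\begin{proof}
By \eqref{weights}, the systems \eqref{A} and \eqref{Ared} differ by $O(\eps)$. The system \eqref{Ared} is triangular, and \eqref{sphere} solves it up to $O(\eps)$ errors in $p$ and $T$. At the profile, $g^{-1}=I-y\otimes y$, and $1/p^s$ and $1/W^s$ are known. By \eqref{Sid}, the derivative of $S\cdot(V/W)$ with respect to $W$ is multiplication by $-1/W^s$. The implicit function theorem applies, with uniform constants by Lemma \ref{alg}.
\end{proof}

These maps act at each fixed $\xi$, and by local uniqueness they agree in the different spaces. The maps $V,W,\bar u$ in \eqref{Ared} do not depend on $\Pi$. We may also regard $\theta^2\in[0,1]$ in \eqref{sphere} as an independent parameter, on which these three maps depend smoothly.

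Since $\theta^2\varpi^2=\eps$, the last two equations in \eqref{E} become
\begin{align}
\partial\Pi&=B\cdot\nabla\bar u+2\bar u+\theta^2\dv(a\Pi y),\label{red2}\\
(D_B-1+\theta^2)Q&=\bar u(B\cdot\nabla)\nabla X-\frac{\theta^2\nabla\Pi}{\Pi W},\label{red3}
\end{align}
up to $\eps$ times bounded holomorphic maps into $\fA^{-1}$. Here $B,W,\bar u$ are taken from \eqref{Ared}.

The triple $(b_0,p_w,Q^s)$ solves \eqref{red3} exactly. To check this, write $\varpi Q^s=(\varpi N\sqrt z)\,fy/\sqrt z$ and note that
\[
\varpi^2N^2z=(1-\eps)\xi^2z-2\eps\log p_w .
\]
The operator $\Lambda-\xi\partial_\xi$ annihilates $\xi^2z$ and $y/\sqrt z$, while $\Lambda f=zf^3$ and $\Lambda\nabla b_0=f^3y$.

\subsection{Differential relations for the limit solution}
Let $(w,\psi,q)$ be variations of $(X,\Pi,Q)$ at the spherical profile, and denote the induced variations by primes. From \eqref{Ared},
\begin{equation}\label{var}
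\begin{gathered}
V'=(I-y\otimes y)(q-Nz\nabla w)-\frac{W^s}fy\Lambda w,\qquad W'=W^sS\cdot\frac{V'}{W^s},\\
B'=\frac{V'-yW'}{W^s},\qquad \bar u'=fy\cdot V'+W^s\Lambda w .
\end{gathered}
\end{equation}
Linearize \eqref{red3} at $(b_0,p_w,Q^s)$. Using $\Pi^s$ in place of $p_w$ would change the coefficients by $O(\theta^2\xi^3)=O(\eps)$. With $\kappa=1/(p_wW^s)$ we get
\begin{equation}\label{lin3}
\cL q=Nz\Lambda\nabla w-\theta^2\kappa\nabla\psi+\cB_1(\nabla w,\theta^2\psi),\qquad \cL=\Lambda-\xi\partial_\xi-1+\theta^2+\cB .
\end{equation}
The operators $\cB$ and $\cB_1$ have order zero. Explicitly, with $w=0$ in \eqref{var},
\[
\cB q=(B'\cdot\nabla)Q^s-\bar u'\Lambda\nabla b_0-Nz(B'\cdot\nabla)\nabla b_0-\frac{\theta^2W'\nabla p_w}{p_w(W^s)^2}.
\]
Replace each coefficient by its lowest Taylor term at $y=0$. This gives
\begin{equation}\label{Bsplit}
\cB q=q-(1-\mu)\,y(S\cdot q)+\cB^+q,\qquad \mu=\frac{8\theta^2}{3+5\theta^2}\in[0,1],
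\end{equation}
where $\cB^+$ has order zero and strictly raises the order of vanishing at $y=0$.

\begin{lem}[Transport estimates]\label{transport}
Consider the problem $\cL q=F$ with $q=q_1$ at $\xi=1$.
\begin{enumerate}
\item It has a unique solution, and
\begin{gather*}
\sn{q/\theta}\le C\big(\sn{F/\theta}_{-1}+\eps^{-1/2}\wn{q_1}\big),\\
\int\nm q_3^2\dd m\le C\Big(\int\nm F_2^2\dd m+\nm{q_1}_{5/2}^2+\eps\sn{q/\theta}^2\Big).
\end{gather*}
\item Set $\theta=0$ in $\cL$ and replace $R$ by $R_1$. If $F$ and $q_1$ vanish to second order at $y=0$, then so does $q$, and $\sn q\le C(\sn F_{-1}+\wn{q_1})$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{Sid}, the map $q\mapsto y(S\cdot q)$ is a bounded projection. It preserves degrees and vanishes on constants.

First drop $\cB^+$. By \eqref{weights} and \eqref{Bsplit}, the part of $q/\theta$ of degree $n$ splits into two components. Each solves an equation
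\[
(k-\xi\partial_\xi)v=G,
\]
with $k=n+1$ on the kernel of the projection and $k=n+\mu$, $n\ge1$, on its range. In both cases $k\ge(n+1)/2$. So $\sup|v|\le|v(1)|+2\sup|G|/(n+1)$, and $v$ is continuous at $\xi=0$ if $G$ is. Summing over $n$ gives the first estimate, since $\theta(1)=\sqrt\eps$.

Now restore $\cB^+$ by a Neumann series. Its $i$-th term vanishes to order $i$ at $y=0$, and the solution operator gains a factor $C/(n+1)$ in degree $n$. The $i$-th term is therefore bounded by $C^i/i!$ times the data, and the series converges. Uniqueness follows degree by degree. Part (2) is proved in the same way without the weight. There $k$ equals $n$ or $n-1$, with $n\ge2$.

For the second estimate, write the equation as $(\Lambda-\xi\partial_\xi)q=G$, where $G=F+(1-\theta^2-\cB)q$. Pair the part of degree $n$ with $q_n$ and integrate in $\mathrm dm$. Since $(\xi^2\varpi)_\xi\ge2\xi\varpi$, we obtain
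\[
(n+1)^2\int\nm{q_n}_0^2\dd m\le(n+1)\nm{q_n(1)}_0^2+\int\nm{G_n}_0^2\dd m .
\]
Multiply by $(n+1)^4$ and sum up to some degree. As $\cB$ does not lower degrees, only the same truncation of $q$ appears on the right, in the norm $\nm\cdot_2$. By \eqref{emb} it can be absorbed, at the cost of $C\int\wn q^2\dd m\le C\eps\sn{q/\theta}^2$. Then remove the truncation.
\end{proof}

The acoustic part of the system will be governed by the operator and the function
\begin{equation}\label{KG}
\cK=\frac{T^s}{(p^s)^2W^s}+\frac{\theta^2}{p_w^2(W^s)^3}(1-S\cdot S),\qquad \mathcal G=(1-z)W^s .
\end{equation}
Let $K$ be the function obtained from $\cK$ when $S\cdot S$ is replaced by $\bar z/R^4$. At real points of the sphere $|y|=R$, it has to leading order the sign of the local Mach number minus one. The next lemma extends this sign to the whole complex sphere.

\begin{lem}\label{sign}
There is $c>0$ such that, for small $\eps$, all $\xi\in[0,1]$ and $|y|=R$,
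\[
\re(p_w^2K)\ge c,\qquad \re(\mathcal G/p_w^2)\ge c .
\]
\end{lem}
\begin{proof}
Both expressions are continuous in $(z,\xi,\theta,\nu)$ on the compact set $\{|z|\le2/5\}\times[0,1]^3$. Since $\xi\theta\le\sqrt\eps$, it suffices to prove positivity when $\xi\theta=0$. Write $\angle$ for the modulus of the argument. We have $\angle(1-z)<23.6^\circ$ and $\angle p_w<32.3^\circ$. By \eqref{series},
\[
\Big|(1-z)\ell-\frac83\Big|\le\frac83\Big(\frac2{15}+\frac1{45}\cdot\frac87\Big)<\frac{13}{30}.
\]
Since $(W^s)^2=(1-\theta^2)(1-z)+\theta^2(1-z)\ell$, it follows that $\angle W^s<11.8^\circ$.

If $\xi=0$, then
\[
p_w^2K=\frac{(1-\theta^2)(1-z)+\theta^2H}{(W^s)^3},\qquad H=(1-z)\ell+1-\frac{\bar z}{R^4}.
\]
Here $|H-\frac{11}3|<\frac{13}{30}+\frac52=\frac45\cdot\frac{11}3$, so $\angle H<53.2^\circ$. Thus $\angle(p_w^2K)<53.2^\circ+35.4^\circ<90^\circ$.

If $\theta=0$, then $p_w^2K=T^s(p_w/p^s)^2/W^s$ and $|p_w/p^s-1|\le2/9$. Thus $\angle(p_w^2K)<23.6^\circ+25.8^\circ+11.8^\circ<90^\circ$.

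Finally $|(1-z)/p_w-1|\le2/7$, so $\angle(\mathcal G/p_w^2)<11.8^\circ+16.7^\circ+32.3^\circ<90^\circ$. None of these functions vanishes.
\end{proof}

\subsection{The limit solution for a general body}
Setting $\theta=0$ and $X=b$ in \eqref{red3} gives the equation of particles that slide freely on the body:
\begin{equation}\label{outer}
(D_B-1)Q=\bar u(B\cdot\nabla)\nabla b,\qquad Q=\nabla b\ \text{ at }\xi=1 .
\end{equation}

\begin{lem}\label{limit}
For small $\eta$, problem \eqref{outer} has a solution $Q^o=\nabla b_0+O(\eta)$. Denote the corresponding quantities \eqref{Ared} by $B^o,W^o,\bar u^o$. Then
\begin{equation}\label{gradW}
\nabla W^o(0,\xi)=\tfrac13\xi\,\nabla\Delta b(0)+O(\eta^2).
\end{equation}
\end{lem}
\begin{proof}
If $Q=P(\xi)y+O(|y|^2)$, then $B=2Py/\tr P+O(|y|^2)$. So \eqref{outer} holds in degrees $0$ and $1$ exactly when
\[
\xi P_\xi+P=\frac{2P^2}{\tr P},\qquad P(1)=\nabla^2b(0).
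\]
Write $\nabla^2b(0)=\alpha I+P_0$ with $P_0$ trace free, so that $P_0^2=k^2I$. The solution is
\[
P=\sqrt{\alpha^2-(1-\xi^2)k^2}\;I+\xi P_0=I+O(\eta).
\]
Put $Q=\nabla b_0+(P-I)y+q$, where $q$ vanishes to second order at $y=0$. Then \eqref{outer} reads $\cL q=F(q)$, with $\theta=0$ in $\cL$, and $q(1)=O(\eta)$. Both $F(q)$ and $q(1)$ vanish to second order. Work on the ball of radius $R_1$. By Lemma \ref{ift} and Cauchy's estimates, $\sn{F(0)}_{-1}\le C\eta$, and $F$ has Lipschitz constant $C\eta$ on any ball $\sn q\le C'\eta$. Lemma \ref{transport}(2) and the contraction principle give the solution.

Let $Q_2$ be its part of degree $2$. It satisfies $(2-\xi\partial_\xi)Q_2-y(S\cdot Q_2)=O(\eta^2)$. Applying $S\cdot$ gives $(1-\xi\partial_\xi)S\cdot Q_2=O(\eta^2)$. At $\xi=1$ we have $S\cdot Q_2=\frac13y\cdot\nabla\Delta b(0)$. The linear part of $W^o$ is $S\cdot Q_2+O(\eta^2)$, and \eqref{gradW} follows.
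\end{proof}

Our approximate solution is
\begin{equation}\label{app}
\begin{gathered}
X_0=b\big(r(y,0)y\big),\qquad Q_0=Q^o+(N-1)\nabla b_0,\\
\Pi_0=1+p_\infty-\int_\xi^1\big(B^o\cdot\nabla\bar u^o+2\bar u^o\big)\xi^2\dd\xi .
\end{gathered}
\end{equation}
It differs from the spherical profile by $O(\eta+\eps)$. It satisfies the first two conditions in \eqref{BC} exactly, and the third up to $O(\eps)$.

\begin{lem}\label{resid}
The residuals of \eqref{app} in the three equations \eqref{E} are $O(\theta^2)$, $O(\theta^2)$ and $O(\theta\eta')$, respectively.
\end{lem}
\begin{proof}
The first claim holds since $\partial X_0=0$. The second holds since $N-1$ and $1-\xi/\varpi$ are $O(\theta^2)$.

For the third, we may use \eqref{red3} and replace $X_0$ by $b$, at a cost $O(\eps)$. Express $\xi\partial_\xi Q^o$ by \eqref{outer} and $\xi\partial_\xi\theta^2$ by \eqref{weights}. The residual is then a smooth function of $\theta^2$ and of $(\nabla b,\Pi_0,Q^o)$, and it vanishes at $\theta=0$. So it differs by $O(\theta^2(\eta+\eps))$ from the residual of the spherical profile. The latter is $O(\theta^2\xi^3)=O(\eps)$.
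\end{proof}

\section{The detached shock for a body without symmetry}\label{s4}

\subsection{Some a priori estimates}
For pairs $(w,\psi)$ with $w=0$ at $\xi=0$ and $\psi=0$ at $\xi=1$, define
\[
E_a^2=\int_0^1\Big(\nm w_4^2+\theta^2\nm\psi_3^2+\theta^{-2}\nm{\partial w}_3^2+\nm{\partial\psi}_2^2\Big)\dd m .
\]
The weight $\theta^{-2}$ comes from the first equation in \eqref{E}, which expresses conservation of mass.

\begin{thm}[Narrow estimate]\label{narrow}
We have
\[
\sup_\xi\nm w_3\le\sqrt\eps\,E_a,\qquad \sup_\xi\nm\psi_2\le E_a,\qquad \nm{w(1)}_{7/2}\le C\eps^{1/4}E_a .
\]
In particular,
\begin{equation}\label{low}
\int\big(\nm w_3^2+\theta^2\nm\psi_2^2\big)\dd m\le2\eps E_a^2,\qquad \sn{\nabla w/\theta}+\sn\psi\le CE_a .
\end{equation}
\end{thm}
\begin{proof}
For the first two bounds, integrate $\partial w$ from the wall and $\partial\psi$ from the shock, and use \eqref{weights}. For the third, integrate $\partial(\xi^3\nm w_{7/2}^2)$. Since $\partial\xi^3\le3$ and $\xi\theta\le\sqrt\eps$,
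\[
\nm{w(1)}_{7/2}^2\le\int\big(3\nm w_3+2\sqrt\eps\,\theta^{-1}\nm{\partial w}_3\big)\nm w_4\dd m\le C\sqrt\eps\,E_a^2 .
\]
Then \eqref{low} follows from \eqref{emb} and \eqref{weights}.
\end{proof}

\begin{thm}[Acoustic estimate]\label{acoustic}
For small $\eps$, the problem
\[
\partial w=\theta^2\cK\psi+\theta F_1,\qquad \partial\psi=\Lambda(\mathcal G\Lambda w)+F_2,\qquad w(0)=0,\quad\psi(1)=0
\]
has a unique solution with $E_a<\infty$, and $E_a^2\le C\int(\nm{F_1}_3^2+\nm{F_2}_2^2)\dd m$.
\end{thm}
\begin{proof}
Put $\psi=p_w^2\varphi$. The factor $p_w^2$ is independent of $\xi$, and it and its inverse are known. With the inner product of $\nm\cdot_0$,
\[
\partial\langle\LL^3w,\LL^3\varphi\rangle=\langle\LL^3\partial w,\LL^3\varphi\rangle+\langle\LL^4w,\LL^2\partial\varphi\rangle .
\]
The operators $\LL$ and $S$ and the known functions commute up to terms of lower order. Also $R^4S\cdot S$ is the adjoint of multiplication by $z$. Hence
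\begin{align*}
\langle\LL^3\cK(p_w^2\varphi),\LL^3\varphi\rangle&=\int_{|y|=R}p_w^2K\,|\LL^3\varphi|^2+O(\nm\varphi_2\nm\varphi_3),\\
\langle\LL^2p_w^{-2}\Lambda(\mathcal G\Lambda w),\LL^4w\rangle&=\int_{|y|=R}p_w^{-2}\mathcal G\,|\LL^4w|^2+O(\nm w_3\nm w_4).
\end{align*}
Take real parts and integrate in $\mathrm dm$. The boundary terms vanish, and Lemma \ref{sign} gives
\[
\int\big(\nm w_4^2+\theta^2\nm\psi_3^2\big)\dd m\le C\int\big(\nm{F_1}_3^2+\nm{F_2}_2^2+\nm w_3^2+\theta^2\nm\psi_2^2\big)\dd m .
\]
By the equations, the right side also bounds the other two terms of $E_a^2$. Its last two terms are absorbed by \eqref{low}. This proves the estimate and uniqueness.

For existence, project the equations for $(w,\varphi)$ onto polynomials of degree at most $n$. The projection is self-adjoint and commutes with $\LL$, so the estimate holds uniformly in $n$. The projected problem is a two-point problem for a finite system of linear ordinary differential equations, for which uniqueness implies existence. A weak limit as $n\to\infty$ is the required solution.
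\end{proof}

\subsection{Separation of the acoustic and vortical parts}
Write $(X,\Pi,Q)=(X_0+w,\Pi_0+\psi,Q_0+q)$. Guided by \eqref{lin3}, we introduce a new unknown $\tilde q$ by
\begin{equation}\label{qtilde}
q=\tilde q+Nz\nabla w-\theta^2\kappa S\psi .
\end{equation}
Set
\[
h=(\nabla w,\psi,\tilde q),\qquad Z=(\nabla w,\theta\psi,\tilde q).
\]

\begin{lem}\label{form}
For $\sn h$ small, \eqref{E} and \eqref{BC} are equivalent to
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&\partial w=\theta^2\cK\psi+\theta\big(\cB_2\tilde q+\mathcal R_1(h)\big),&&w(0)=0,\\
&\partial\psi=\Lambda(\mathcal G\Lambda w)+\Lambda\cB_3\tilde q+\mathcal R_2(h),&&\psi(1)=0,\\
&\cL\tilde q=\cB_4(\nabla w,\theta\psi)+\mathcal R_3(h),&&\tilde q(1)=(1-Nz)\nabla w(1)+q_0 .
\end{aligned}\right.
\end{equation}
The $\cB_i$ have order zero, and $q_0=O(\eps)$. At $h=0$ we have $\mathcal R_1,\mathcal R_2=O(\theta)$ and $\mathcal R_3=O(\theta\eta')$.

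For two arguments $h,h^*$, write $\hat h=h-h^*$, define $\hat Z$ and $\hat{\mathcal R}_i$ likewise, and put $\delta=\eta'+\sn h+\sn{h^*}$. Then at each $\xi$,
\begin{equation}\label{Rhigh}
\nm{\hat{\mathcal R}_1}_3+\nm{\hat{\mathcal R}_2}_2+\nm{\hat{\mathcal R}_3}_2\le C\Big(\delta\nm{\hat Z}_3+\big(\nm Z_3+\nm{Z^*}_3\big)\wn{\hat h}+\nm{\hat Z}_2\Big).
\end{equation}
Moreover,
\begin{equation}\label{Rlow}
\sn{\hat{\mathcal R}_3/\theta}_{-1}\le C\delta\sn{\hat Z/\theta}.
\end{equation}
\end{lem}
\begin{proof}
{\bf Step 1: the linear terms.} Write $\simeq$ for equality up to linear terms whose $\nm\cdot_3$ norm is at most $C(\nm Z_2+\sqrt\eps\nm Z_3)$. Insert \eqref{qtilde} in \eqref{var} and use \eqref{Sid} and $\kappa/f=a$. We get
\begin{align*}
W'&\simeq S\cdot\big((I-y\otimes y)\tilde q\big)+\theta^2\kappa(1-S\cdot S)\psi-(W^s/f)\Lambda w,\\
\bar u'&\simeq f^{-1}y\cdot\tilde q-\theta^2a\psi+\mathcal G\Lambda w .
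\end{align*}
In \eqref{Ared} the variations $T'$ and $p'-\psi$ carry a factor $\varpi$, and $T^s/p^s=1/p_w+O(\varpi)$. Since $\theta\varpi=\sqrt\eps$,
\[
\theta A'\simeq-\theta\Big(\frac{T^s\psi}{(p^s)^2W^s}+\frac{W'}{p_w(W^s)^2}+a\Lambda w\Big).
\]
The terms in $\Lambda w$ cancel, because $a=1/(p_wW^sf)$. So $-\theta A'\simeq\theta\cK\psi+\cB_2\tilde q$. This is the linear part of the first equation.

In the linearization of \eqref{red2}, the terms of first order are $\Lambda\bar u'+\theta^2a\Lambda\psi$. The terms in $\psi$ cancel. What remains is $\Lambda(\mathcal G\Lambda w)+\Lambda(f^{-1}y\cdot\tilde q)$, up to terms whose $\nm\cdot_2$ norm is at most $C(\nm Z_2+\sqrt\eps\nm Z_3)$.

Finally insert \eqref{qtilde} in \eqref{lin3}. The terms $Nz\Lambda\nabla w$ and $\theta^2\kappa\nabla\psi$ cancel, since $\Lambda S=\nabla-2S$. By \eqref{weights}, differentiating the coefficients produces only terms of the form $\cB_4(\nabla w,\theta\psi)$. Up to sign, there remain
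\[
Nz\,\xi\nabla w_\xi=Nz\,\xi^2\varpi\nabla\partial w\qquad\text{and}\qquad\theta^2\kappa\,\xi S\psi_\xi=j\kappa S\partial\psi .
\]
In these we substitute the first two exact equations \eqref{E}, which gives an equivalent system. Both terms then become $j$ times bounded holomorphic maps into $\fA^{-1}$, and $j\le\eps$.

The boundary conditions follow from \eqref{BC}. The values at $h=0$ come from Lemma \ref{resid}.

{\bf Step 2: the nonlinear terms.} Besides the linear terms discarded in Step 1, the $\mathcal R_i$ contain terms of two kinds.

The first kind is $\eps$ times a bounded holomorphic map. The second kind is the difference between a bounded holomorphic map and its linearization at the spherical profile. The maps take values in $\fA$ for $i=1$ and in $\fA^{-1}$ for $i=2,3$. By \eqref{Ared}--\eqref{red3}, each map of the second kind either depends on $(\nabla w,q)$ alone or carries a factor $\theta$.

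Fix $\xi$, and let $\mathcal N$ be a term of the second kind, with values in $\fA$ say. Let $v,v^*$ be its two arguments and $\hat v=v-v^*$. Use the norm $\wn\cdot+\lambda\nm\cdot_3$ with
\[
\lambda=\frac{\delta}{\delta+\nm v_3+\nm{v^*}_3}.
\]
In this norm both points lie within $C\delta$ of the spherical profile. By Cauchy's estimates, $\mathcal N$ has Lipschitz constant $C\delta$ there. Dividing by $\lambda$ and using \eqref{emb}, we get
\[
\nm{\mathcal N(v)-\mathcal N(v^*)}_3\le C\Big(\delta\nm{\hat v}_3+\big(\nm v_3+\nm{v^*}_3\big)\wn{\hat v}\Big).
\]
If $v=(\nabla w,q)$, then $\nm v_3\le C\nm Z_3$. If $v$ contains $\psi$, the factor $\theta$ gives $\theta\nm v_3\le C\nm Z_3$. Terms of the first kind are treated in the same way, using $\eps\le\theta\sqrt\eps$. This proves \eqref{Rhigh}.

For \eqref{Rlow}, apply Cauchy's estimates in the norm $\sn\cdot$. The derivatives of all the maps act at fixed $\xi$, so they commute with multiplication by $1/\theta$. The only linear terms put into $\mathcal R_3$ have coefficients $O(\eps)$. Since $\sn{\hat h}\le C\sn{\hat Z/\theta}$, the same distinction of cases gives \eqref{Rlow}.
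\end{proof}

\subsection{The existence of the solution}
For $(w,\psi,\tilde q)$, define
\[
E_t=\Big(\int\nm{\tilde q}_3^2\dd m\Big)^{1/2},\qquad L=\sn{\tilde q/\theta},\qquad \mathbf n=E_a+E_t+L .
\]
By \eqref{low}, $\sn h+\sn{Z/\theta}\le C\mathbf n$. By \eqref{emb}, \eqref{weights} and H\"older's inequality,
\begin{equation}\label{interp}
\Big(\int\nm Z_2^2\dd m\Big)^{1/2}\le C\big(\sqrt\eps\,\sn{Z/\theta}\big)^{1/3}(E_a+E_t)^{2/3}\le C\eps^{1/6}\mathbf n .
\end{equation}

\begin{thm}\label{fixed}
For small $\eta$ and $\eps$, the system \eqref{sys} has a solution with $\mathbf n\le C\eta'$. It is real for real $y$.
\end{thm}
\begin{proof}
Given $(w,\psi,\tilde q)$, insert it in the terms $\cB_i$ and $\mathcal R_i$ of \eqref{sys} and in the boundary value of $\tilde q$. Solve the resulting linear problems by Theorem \ref{acoustic} and Lemma \ref{transport}(1). This defines a map $\Phi$.

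Take two arguments with $\mathbf n\le\varrho$. Let $E_a,E_t,L,\mathbf n$ now denote the norms of their difference, and let primes denote the norms of the difference of their images. Put $\tau=\eta+\eps^{1/6}+\varrho$. By \eqref{Rhigh} and \eqref{interp}, the left side of \eqref{Rhigh} has norm at most $C\tau\mathbf n$ in $L^2(\mathrm dm)$. The same bound holds for the $\nm\cdot_2$ norm of the term $\cB_4$. By Theorem \ref{narrow}, the boundary value of $\tilde q$ is at most $C\eps^{1/4}E_a$ in $\nm\cdot_{5/2}$ and at most $C\sqrt\eps E_a$ in $\wn\cdot$. Together with \eqref{low} and \eqref{Rlow}, this gives
\[
E_a'\le CE_t+C\tau\mathbf n,\qquad L'\le CE_a+C\tau\mathbf n,\qquad E_t'\le C\tau\mathbf n+C\sqrt\eps\,L' .
\]
Choose a constant $M\geq 4C+1$, and use the equivalent norm $E_a+ME_t+M^{-1}L$. In this norm $\Phi$ has Lipschitz constant at most $1/2$ when $\tau$ is small.

By Lemma \ref{form} and \eqref{weights}, $\Phi(0)$ has norm at most $C\eta'$. So $\Phi$ is a contraction of a ball of radius $C\eta'$. It commutes with the conjugation $F\mapsto\overline{F(\bar y)}$, and hence its fixed point is real.
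\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}, parts (1) and (2)]
By Theorem \ref{fixed} and Lemma \ref{ift}, the functions $\nabla X,B,V,W,\bar u,p,T$ differ from their values for the spherical profile by at most $C\eta'$ in $\sn\cdot$. Also
\begin{equation}\label{Wout}
\sn{(W-W^o)/\theta}\le C .
\end{equation}
By Cauchy's estimates, the same bounds hold for their $y$-derivatives on smaller balls.

All these functions are continuous for $0\le\xi\le1$. For $\xi>0$, the equations \eqref{E} express the $\xi$-derivatives of $(X,\Pi,Q)$ through $y$-derivatives and the maps of Lemma \ref{ift}, which are smooth in $\xi$. Induction on a decreasing sequence of radii shows that the solution is smooth for $|y|<R$ and $0<\xi\le1$.

For real $y$ we have $W,p,T>0$, and $Y(\cdot,\xi)$ is $C^1$ close to the identity. By \eqref{det}, along a line $Y=\mathrm{const}$,
\begin{equation}\label{thick}
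\frac{\mathrm dx}{\mathrm d\xi}=-\frac{\eps\xi}{\varpi}\,\frac{T}{JpW}<0 .
\end{equation}
So $\Gamma$ is injective, and its image covers $\overline\Omega$. Integrating \eqref{thick} gives $C^{-1}\eps\le b-\sigma\le C\eps$. Lemma \ref{equiv} now gives a solution of Problem 1, since $\rho\ge1/(C\eps)>1$.

As $\sigma$ is $C^2$ close to $b_0$, it is strictly convex and has exactly one critical point $t_0$. Behind this point $|\bu|=1/\rho\le C\eps$, while the square of the sound speed is $\gamma\eps T$. So the flow there is subsonic.

For $z\ge1/3-C\eps$, we have $|\bu|^2=\varpi^2(N^2z+O(\eta'))$ and $T\le1$. The square of the local Mach number is therefore at least
\[
\gamma^{-1}\Big((\theta^{-2}-1)(z-C\eta')-2\log p_w-C\eta'\Big)\ge2\log\tfrac95-C\eta'>1 .
\]
There also $U\cdot Y=\varpi(W^sz+O(\eta'))>0$.
\end{proof}

\section{The stagnation streamline and the entropy on the body}\label{s5}

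In this section $y$ is real, and $O(\cdot)$ has its usual meaning.

\subsection{The stagnation streamline}
\begin{proof}[Proof of Theorem \ref{thm1}, part (3)]
Let $\mathbb D$ be a closed disc about $0$ whose radius lies between $\sqrt{3/8}$ and $R$. On $\mathbb D$ we have $B=y+O(\eta')$ in $C^1$. The streamlines solve $-\xi\,\mathrm dy/\mathrm d\xi=B(y,\xi)$. So two distinct streamlines in $\mathbb D$ satisfy
\begin{equation}\label{expand}
\xi^{-1/2}\le\frac{|y(\xi)-\tilde y(\xi)|}{|y(1)-\tilde y(1)|}\le\xi^{-3/2}.
\end{equation}
Since $B$ points outwards on $\partial\mathbb D$, the streamline through $(y,\xi)$ can be followed back to a point $t(y,\xi)$ of the shock. The compact sets $t(\mathbb D,\xi)$ are nested, and by \eqref{expand} they shrink to a point $t_*$ as $\xi\to0$. The streamline $y_*(\xi)$ from $t_*$ is the only one that stays in $\mathbb D$. The entropy is constant along streamlines, so it tends uniformly to its value at $t_*$ as $\xi\to0$.

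The velocity $\varpi WD_B\Gamma$ vanishes only where $\xi=0$ and $B=0$. The field $B(\cdot,0)$ has exactly one zero $y_\infty$. The derivative of $|y_*-y_\infty|$ with respect to $\log(1/\xi)$ is at least $\frac12|y_*-y_\infty|-o(1)$ as $\xi\to0$. Since $y_*$ is bounded, $y_*\to y_\infty$. The same argument with $0$ in place of $y_\infty$ gives $\sup|y_*|\le C\eta'$.
\end{proof}

\subsection{The slope of the shock at the stagnation streamline}
Fix $b$. Let $\fo$ denote any quantity bounded by $C\eta+o(1)$ as $\eps\to0$, where the rate in $o(1)$ may depend on $b$. Put $V_*=V(y_*,\xi)$ and
\[
\be=\frac\eps6\nabla\Delta b(0),\qquad \Theta=\eta\eps+\sup_\xi\Big(|y_*|+\frac{|V_*|}\theta+|\nabla X(0,\xi)|+|\nabla p(0,\xi)|\Big).
\]
Then $|\be|\le C\eta\eps\le C\Theta$.

Along the stagnation streamline the entropy is constant, $p=1+O(\eta')$, and the speed tends to zero. Bernoulli's law then gives $|\bu|^2\le C\eps\eta'$ there. Hence
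\begin{equation}\label{slow}
|V_*|^2/\theta^2\le C\eta',\qquad \Theta^2\le C\eta' .
\end{equation}
On this streamline we use the time $s$ defined by $\mathrm ds=-\theta\dd\xi/(\xi W)$, with $s=0$ at the shock. It runs over $[0,\infty)$, and
\begin{equation}\label{time}
\frac{\mathrm dy_*}{\mathrm ds}=\frac{V_*}\theta,\qquad s\le\frac{C\sqrt\eps}\xi,\qquad \int_0^\infty\xi\dd s\le C\int_0^1\theta\dd\xi=o(1).
\end{equation}

\begin{lem}\label{jets}
We have
\[
\nabla X(0,\xi)=\xi^2\be+\fo\Theta,\qquad t_*=-\be+\fo\Theta,\qquad \nabla p(0,\xi)=-\tfrac{34}{15}\be+O(\xi|\be|)+\fo\Theta .
\]
\end{lem}
\begin{proof}
Unless stated otherwise, all functions are evaluated at $y=0$. We have $V=O(\Theta)$, and hence $\nabla T=O(\Theta+\eps)$. The functions $a,r,\hat r,J$ are even in $y$. So \eqref{A} gives $\nabla(WA)=O(\Theta+\eps)$. By \eqref{gradW} and \eqref{Wout},
\[
\nabla A=-\tfrac13\xi\nabla\Delta b(0)+O(\eta^2+\theta+\Theta+\eps).
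\]
Now $\nabla X=0$ at $\xi=0$, and $X_\xi=-\eps(\xi/\varpi)A$ with $\xi/\varpi=1+O(\theta^2)$. Integration gives the first formula.

By \eqref{BC} and \eqref{A}, $\nabla\sigma(t_*)=Q(t_*,1)=O(\sqrt\eps\,\Theta)$. Also $\nabla\sigma(t_*)=\nabla X(0,1)+(I+O(\eta'))t_*$. This gives the second formula.

By \eqref{time}, $|y_*-t_*|\le C\min(1,s)\Theta\le C\theta\Theta$. Near $y=0$ we have $\nabla V=I+O(\eta'+\theta^2)$. Therefore
\[
V=\be+O(\fo+\theta)\Theta,\qquad B=\be+O(\fo+\theta)\Theta .
\]
Differentiating $\bar u=V\cdot\nabla X+jWA$ gives
\[
\nabla\bar u=(1+\xi^2)\be+O(\fo+\theta)\Theta .
\]
Next take the gradient of the second equation in \eqref{E}. Since $\nabla B=I+O(\eta')$ and $\nabla^2\bar u=2I+O(\eta'+\theta^2)$,
\[
\partial\nabla\Pi=3\nabla\bar u+2B+O(\fo+\theta)\Theta=(5+3\xi^2)\be+O(\fo+\theta)\Theta .
\]
Integrate from $\xi=1$, where $\nabla\Pi=0$, and use $\xi\varpi=\xi^2+O(\eps)$. We get
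\[
\nabla\Pi=-\Big(\tfrac53(1-\xi^3)+\tfrac35(1-\xi^5)\Big)\be+\fo\Theta .
\]
The third formula follows from $J\nabla p=\nabla\Pi-\xi^2\varpi\nabla\bar u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put $\chi=Q(y_*,\xi)/\theta$, and let a dot denote $\mathrm d/\mathrm ds$. Along the stagnation streamline, \eqref{A} gives
\[
\nabla X=O(\Theta),\qquad \bar u=O(|V_*|\Theta+j),\qquad \bar U=V_*+O(\eps\Theta).
\]
Hence $\dot y_*=\chi+\fo\Theta$. The third equation in \eqref{E} reads
\[
\dot\chi=-\frac{T\nabla p}p+\frac W{\theta^2}\Big(\bar u\,O(|V_*|+j)+O(\eps|\bar U|)\Big).
\]
By \eqref{slow} and the definition of $j$, the last term is $O(\eta'\Theta+\xi\Theta+\eps\xi^4)$. Moreover $T/p=1+O(\eta')$ and
\[
\nabla p(y_*,\xi)=\nabla p(0,\xi)-\big(\tfrac83I+O(\eta'+\xi)\big)y_* .
\]
Put $k=\sqrt{8/3}$ and $\zeta=y_*+\frac{17}{20}\be$. By Lemma \ref{jets},
\[
\dot\zeta=\chi+\fo\Theta,\qquad \dot\chi=k^2\zeta+O(\fo+\xi/\eta)\Theta,\qquad \zeta(0)=-\tfrac3{20}\be+\fo\Theta .
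\]
Both $\zeta$ and $\chi$ are bounded on $[0,\infty)$. Integrate the equation for $\chi+k\zeta$ from infinity, and the equation for $\chi-k\zeta$ from $0$. By \eqref{time}, the term $\xi/\eta$ contributes only $o(1)$. We obtain
\[
\chi+k\zeta=\fo\Theta,\qquad \chi-k\zeta=\tfrac3{10}k\,e^{-ks}\be+\fo\Theta .
\]
Together with Lemma \ref{jets}, this gives $\Theta\le C\eta\eps+\fo\Theta$. So $\Theta\le C\eta\eps$ if $\eta_0$ and $\eps$ are small. Since $\nabla\sigma(t_*)=\sqrt\eps\,\chi(0)$, we conclude that
\[
\nabla\sigma(t_*)=\sqrt\eps\Big(\tfrac3{20}k\,\be+\fo\,\eta\eps\Big).
\]
This is \eqref{slope}.

Now suppose that $|\nabla\Delta b(0)|>C_0\eta^2$, with $C_0$ large, and fix $\eps$ so small that $\nabla\sigma(t_*)\ne0$. Then $t_*\ne t_0$. The entropy behind a shock has positive derivative with respect to the upstream normal Mach number, when the latter exceeds $1$ \cite{CF}. Here this Mach number is $\mathbf M(1+|\nabla\sigma|^2)^{-1/2}$. So the entropy $\Sigma_1(t)$ behind the shock has its strict maximum at $t_0$. Also $\nabla\Sigma_1(t_*)\ne0$, because $\nabla^2\sigma$ is invertible. The entropy on the body is $\Sigma_1(t_*)<\Sigma_1(t_0)$.

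Finally, suppose that the vorticity $\omega$ is bounded near the stagnation point. Since $\mathcal H$ is constant, Crocco's relation gives
\[
\omega\times\bu=\frac{p}{(\gamma-1)\rho}\,\nabla_{(x,Y)}\Sigma .
\]
So $\Sigma$ is Lipschitz there. By \eqref{thick}, the point $\Gamma(y,\xi)$ is at distance $O(\xi^2)$ from the wall, with constants that may now depend on $\eps$. Hence
\[
|\Sigma_1(t(y,\xi))-\Sigma_1(t_*)|\le C\xi^2
\]
for small $\xi$ and $|y-y_*(\xi)|\le\varrho$, with some fixed $\varrho>0$. By \eqref{expand}, the points $t(y,\xi)$ in question cover the disc of radius $\varrho\xi^{3/2}$ about $t_*$. This contradicts $\nabla\Sigma_1(t_*)\ne0$ as $\xi\to0$.
\end{proof}

\end{document}
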